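# A universal energy bound for stable and finite-index solutions of the Allen–Cahn equation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bounded stable solution of $\Delta u=u^3-u$ in $\mathbb R^n$ has energy at most $C(n)R^{n-1}$ in every ball of radius $R$, in every dimension. For $n\ge4$ the same holds for all solutions of finite Morse index, with a constant independent of the solution and of its index. Energy growth of this order was previously known only for $n\le9$. The method also shows that stable minimal hypercones with smooth embedded link have density at most $C(n)$.

## 1. Introduction

Let $u$ be a bounded solution of $\Delta u=u^3-u$ in $\mathbb R^n$. Its energy and second variation are
$$\mathcal E(\Omega)=\int_\Omega e,\qquad e=\tfrac12|\nabla u|^2+\tfrac14(1-u^2)^2,\qquad \mathcal Q(\varphi)=\int|\nabla\varphi|^2+(3u^2-1)\varphi^2 .$$
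The passage from solutions to minimal hypersurfaces [HT, TW] requires the bound $\mathcal E(B_R)\le CR^{n-1}$. This is elementary for minimizers. Whether it follows from stability, or from finite Morse index, is a central question around De Giorgi's conjecture. The best known results are as follows.

* Finite index implies the bound for $n=2$ [WW] and for $n=3$ [LWWW, Hu].
* Stable solutions are one-dimensional for $n=3$ [L1, CFFFS]. OpenAI [OAI] proved this for $n\le7$.
* Long and Zou [LZ], building on [OAI], proved the bound for finite index and $4\le n\le9$, with a constant depending on $u$.

To my knowledge the case $n\ge10$ was open, even for stable solutions. The argument of [LZ] follows one pair of adjacent transition layers, and its Appendix C shows that the comparison used there fails from $n=10$ on. For $n\ge11$ a pair of layers need not be unstable at all, because the Liouville equation governing their separation has stable solutions (compare [ADW]).

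**Theorem A.** *For every $n$ there is a constant $C(n)$ with the following property. If $u$ is stable, or if $n\ge4$ and $u$ has finite Morse index, then*
$$\mathcal E(B_R(x))\le C(n)R^{n-1}\qquad\text{for all }x\in\mathbb R^n,\ R>0 .$$

In particular this covers all monotone solutions, with no assumption on their limits. By [HT, TW], for $n\ge8$ every blow-down of a nonconstant finite-index solution is a stationary integral cone of density at most $C(n)$, smooth and stable outside a set of dimension at most $n-8$. For $n=10$ it has multiplicity one, by [L2, Theorem 1.3].

**Theorem B.** *For $n\ge3$, every stable minimal hypercone in $\mathbb R^n$ with smooth, closed, embedded link has density at most $C(n)$.*

Such cones are flat for $n\le7$ [Si]. The case $n=8$ was recently obtained in [DSTV] using the stable Bernstein theorem in $\mathbb R^7$.

**The new idea** (Sections 6 and 7) is to follow many layers at once. We construct a function $Z$ on the zero set that counts nearby layers and is almost subharmonic. Large energy density produces stacks of $Q$ layers of total thickness $L$. These stacks persist to distance $e^{cL}$, with $c$ independent of $Q$. Stability allows them to persist only to distance $e^{CL/Q}$, which is a contradiction for large $Q$. No sharp constant enters this comparison, so it works in every dimension.

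The errors are controlled by a fourth-moment curvature estimate (Theorem 5.1). Its proof follows the scheme of [OAI] as presented in [LZ]. The defect equation, the penalized reach, the gluing of test functions and the slowly decaying profile come from those papers. The version in [LZ] is stated for $n\le9$ and uses a sheeting theorem limited to $n\le10$, so Sections 2–5 give a complete dimension-free proof. Lemma 3.3 replaces sheeting and uses a barrier in the style of White [Wh]. The two-point computation in Proposition 3.5 goes back to Andrews [An] and Brendle [Br].

**Results used.** Besides standard elliptic theory and differential geometry, we use the following. Normalize the density $\Theta(x,r)=c_nr^{1-n}\mathcal E(B_r(x))$ so that a planar transition has $\Theta\to1$ as $r\to\infty$.

* [Mo]: $|\nabla u|^2\le\frac12(1-u^2)^2$, and $\Theta(x,r)$ is nondecreasing in $r$.
* [HT]: for blow-down sequences with locally bounded energy, the normalized energy measures subconverge to the weight of a stationary integral varifold.
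* [Wa, Section 11]: an entire solution with $\lim_{r\to\infty}\Theta\le1$ is constant or a planar transition.

We prove Theorem A for finite index and $n\ge6$. The stable case in lower dimensions follows by adding variables. For $n=4,5$, finite-index solutions are constant or planar by [LZ, Corollary B].

Write $m=n-1$ and $\langle x\rangle=1+|x|$. Constants $c,C$ depend only on $n$ and on parameters already fixed. The constants $C_u,R_u$ may depend on $u$.

## 2. The defect

Sections 2 and 3 do not use stability. Let $u$ be nonconstant, so that $|u|<1$. Put
$$\kappa=\sqrt2,\quad g(s)=\tanh(s/\kappa),\quad G=1-g^2,\quad \sigma=\int_{\mathbb R}G^2,$$
$$q=1-u^2,\quad U=g^{-1}(u),\quad p=\nabla U,\quad D=1-|p|^2\in[0,1].$$
Direct computation gives
$$e=\tfrac14q^2(2-D),\qquad \Delta U=-\kappa uD,\qquad(-\Delta+2-3q)q=-q^2D.\tag{2.1}$$
Let $\Sigma=\{u=0\}$ and $\Sigma_\delta=\Sigma\cap\{D<\delta\}$. At regular zeros put $\nu=p/|p|$, $A=d\nu$, $a=|A|$ and $H=\operatorname{tr}A$. For a normal $N=\pm\nu$ write $A_N=\pm A$ and $H_N=\pm H$. The standard comparison on zero-free balls gives, for every $\xi>0$,
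$$q\le C_\xi e^{-(\kappa-\xi)\operatorname{dist}(\cdot,\Sigma)}.\tag{2.2}$$
For $R\ge1$ let $K(R)=1+\sup_xR^{-m}\mathcal E(B_R(x))$. This function is nondecreasing, and covering gives $K(\lambda R)\le C\lambda K(R)$ for $\lambda\ge1$, and $K(R)\le CR$.

At a zero $z$ we use *adapted coordinates* $x=(x',s)$, centered at $z$ with $e_n=\nu(z)$. At a singular zero any direction will do. Put $w=q-\kappa\partial_su=q(1-p_n)$, so that $0\le w\le2q$ and $w(0)\le D(z)$. By (2.1),
$$(-\Delta+2)w=F:=qw+w^2+2|\nabla'u|^2,\qquad qw\le F\le3qw,\qquad w=Y*F,\tag{2.3}$$
where $Y$ is the fundamental solution of $-\Delta+2$. Harnack's inequality applies to $w$. Also $\nabla'u$ solves the linearized equation, and $|\nabla'u|^2\le w$. Interior estimates therefore give
$$|\nabla^kw|+|\nabla^k\nabla'u|^2\le C_{k,r}\,w(x)\quad\text{on }B_r(x).\tag{2.4}$$
If $D(z)=0$, then $w\equiv0$ and $u$ is planar; we exclude this case. We have $D=2w/q-|p-e_n|^2$, and $H=\partial_\nu D/(2|p|^2)$ on $\Sigma$. Hence
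$$|\nabla^kD|\le C_{k,r}D(z)\ \text{ on }B_r(z),\qquad |\nabla^kA|^2+|\nabla^kH|\le C_kD\ \text{ on }\Sigma_{1/2}.\tag{2.5}$$
Points of $\Sigma_{1/2}$ have graphical neighborhoods of uniform size, each carrying a definite energy. Thus
$$\mathcal H^m(\Sigma_{1/2}\cap B_R(x))\le CK(R)R^m\qquad(R\ge1).\tag{2.6}$$

Since $w$ is a supersolution of $-\Delta+2$, Harnack's inequality gives $w(0)\ge c_\xi e^{-(\kappa+\xi)|x|}w(x)$. Also $q\ge e^{-\kappa|x|}$. Therefore
$$1-p_n+|\nabla p_n|\le C_\xi D(z)e^{(2\kappa+\xi)|x|}.\tag{2.7}$$
Since $\partial_sp=\nabla p_n$, the same bound holds for $|p-e_n|+|U-s|$ on the axis $x'=0$. In particular, for small $D(z)$ the set $\Sigma\cap B_{c\log(1/D(z))}(z)$ is a single graph with curvature at most $CD(z)^{1/4}$.

Put $\mathcal L_0=-\Delta+2-G(s)$ and $f_\lambda(s)=e^{\lambda s/\kappa}(\lambda-g(s))$. Let $f_*(s)>0$ be the bounded solution of $\mathcal L_0f_*=2G$. Since $\mathcal L_0G=2G^2$, we have $\int G^2f_*=\sigma$.

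**Lemma 2.1.** *Consider a sequence of solutions and zeros with $D(z_j)\le C\varepsilon_j\to0$, in adapted coordinates. Along a subsequence, locally smoothly,*
$$w/\varepsilon_j\to W,\qquad p'/\sqrt{\varepsilon_j}\to V(x'),\qquad GD/\varepsilon_j\to\Phi=2W-G|V|^2 .$$
*Here $V$ is harmonic, $V(0)=0$ and $\mathcal L_0W=G^2|V|^2$. On the zero set, $a^2/\varepsilon_j\to|\nabla V|^2$ and $H/\varepsilon_j\to\frac12\Phi_s(x',0)$.*

*Moreover $\Phi=\Phi_0+\Phi_1$, where $\Phi_0\ge0$ is even in $s$ with $\Phi_0(0,s)\ge|\nabla V(0)|^2f_*(s)$, and $\Phi_1$ is an integral, against a nonnegative measure, of the modes*
$$e^{\zeta\cdot x'}f_\lambda(\pm s),\qquad \lambda^2+2|\zeta|^2=4,\quad1\le\lambda\le2 .$$

*Proof.* The first part follows from (2.3)–(2.5), since $\partial_sp'$ and $\Delta p'$ are $O(\varepsilon_j)$. It gives $\mathcal L_0\Phi=2G|\nabla V|^2$.

Let $\Phi_0\le\Phi$ be the increasing limit of the solutions with this right side and zero data on large cylinders. It is even in $s$. Green's functions with pole on the axis are radial in $x'$, and $|\nabla V|^2$ is subharmonic. This gives the lower bound for $\Phi_0$.

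The positive solutions of $\mathcal L_0h=0$ with $h(0)=1$ form a compact convex set. By Harnack's inequality, an extreme point dominates a multiple of each horizontal translate, so it is proportional to that translate. Hence it equals $e^{\zeta\cdot x'}f(s)$, where $f''+Gf=\frac12\lambda^2f$. The ground state of this equation is $f_1=\sqrt G$. So $\lambda\ge1$, and $f$ is a nonnegative combination of $f_\lambda(\pm s)$. Apply Choquet's theorem. ∎

Fix a small $\epsilon_0=\epsilon_0(n)>0$.

**Lemma 2.2.** *There is $P\ge1$ such that, for small $\delta$, the function $I(z)=\sigma^{-1}\int_{-P}^PG(s)^3D(z+s\nu)\,ds$ satisfies on $\Sigma_\delta$*
$$cD\le I\le CD,\qquad(1-\epsilon_0)a^2\le I,\qquad\kappa|H|\le0.85\,I.$$

*Proof.* The first assertion follows from (2.5). For the others it suffices to prove strict inequalities in the limits of Lemma 2.1 with $\varepsilon_j=D(z_j)$. There $I/\varepsilon_j\to\sigma^{-1}\int_{-P}^PG^2\Phi(0,s)\,ds>0$. The bound for $a^2$ follows from $\int G^2f_*=\sigma$ when $P$ is large.

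Only $\Phi_1$ contributes to $H$, and $\frac\kappa2f_\lambda'(0)=\frac12(\lambda^2-1)$. With $y=s/\kappa$, the even part of $f_\lambda$ is
$$(\lambda-1)\cosh\lambda y+\frac{\cosh(\lambda-1)y}{\cosh y}\ge\lambda-1+G .$$
Since $\int G^3=\frac45\sigma$, we get $\sigma^{-1}\int_{-P}^PG^2f_\lambda\ge\lambda-\frac15-o(1)$ as $P\to\infty$. Finally, $\frac12(\lambda^2-1)\le\frac56(\lambda-\frac15)$ on $[1,2]$. ∎

**Lemma 2.3.** *Let $y\in\Sigma$ lie on the boundary of a zero-free open ball of large radius $r$, with inner normal $N$. Then $D(y)\le C/r$ and $H_N(y)\le o(1/r)$, uniformly as $r\to\infty$.*

*Proof.* Let the ball be $B_r(0)$, with $u>0$ inside. Put $\varsigma=(r^2-|x|^2)/2r$, and define $\psi$ by $\psi(0)=0$ and $\psi'=1-\frac Mr(1+e^{-\varsigma})$. For $0<\lambda\le1$, the function $v=\lambda\psi(\varsigma)$ satisfies
$$\Delta v+\kappa g(v)(1-|\nabla v|^2)\ge\frac\lambda r\Big[Me^{-\varsigma}\Big(1-\frac{2\varsigma}r\Big)-n+\kappa Mg(\psi)\Big]>0$$
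if $M=M(n)$ is large. Work first on a slightly smaller ball and increase $\lambda$ to $1$. This gives $U\ge\psi(\varsigma)$.

Hence $D(y)\le C/r$, and along the inner normal $\int_0^sD\le2(s-U)\le C(1+s)^2/r$. Apply Lemma 2.1 with $\varepsilon=1/r$. Every mode except $f_2(-s)$, divided by $G$, grows exponentially as $s\to+\infty$. So $\Phi_1$ is a multiple of $f_2(-s)$, and $\Phi_s(0)\le0$. ∎

## 3. The reach

Fix $\delta_1\ll\epsilon_0^2$. For $\delta_2\ll\delta_1$ there is a smooth nondecreasing function $\vartheta$ that equals $0$ on $[0,1-\delta_1]$, equals $1$ on $[1-\delta_2,1]$, and satisfies $(1-\mu)\vartheta'(\mu)\le\delta_1$. Put
$$\Gamma(\mu)=\gamma\Big(\frac1\mu+\int_0^\mu\frac{\vartheta(r)}{r^2}\,dr\Big),$$
with $\gamma\in[1-\delta_1,1]$ chosen so that $\Gamma(1)=1$. Then $\Gamma$ is nonincreasing, $\gamma\le\mu\Gamma\le1$, and $\Gamma=1$ on $[1-\delta_2,1]$. On $[1-\delta_1,1]$ we have $(1-\mu)|\Gamma''|\le C\delta_1$. The *reach* of a regular zero is
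$$t(z)=\inf_{y\in\Sigma\setminus\{z\}}|y-z|\,\Gamma\Big(\frac{|\nu(z)\cdot(y-z)|}{|y-z|}\Big).$$
Put $t=0$ at singular zeros, and $E=e^{-\kappa t}$.

The two tangent balls of diameter $t$ at $z$ are zero-free, and the principal curvatures are at most $2\gamma/t$ in modulus. Lemma 2.3 and (2.7) give
$$D\le C/t,\qquad t\ge c\log(1/D)\ \text{ for small }D.\tag{3.1}$$
If the infimum is attained at $y$, then $y$ lies on the boundary of a zero-free dilate of a fixed smooth domain. So Lemma 2.3 applies at $y$ with $r=ct$.

Near a point of $\Sigma_{1/2}$, $t$ is the infimum of a $C^2$-bounded family of functions of $z$. For short chords, divide numerator and denominator by $|y-z|^2$ in a graph chart to see this. The denominators that occur are at least $c/(1+t)$. Thus $t$ is locally semiconcave, and
$$|\nabla t|\le C(1+t)^2\quad\text{on }\Sigma_{1/2}.\tag{3.2}$$

For large $\rho$, call a zero $z$ *$\rho$-flat* if $D\le\rho^{-16}$ on $\Sigma\cap B_{\rho^2}(z)$. Then $a\le C\rho^{-8}$ there, so every zero in $B_\rho(z)$ lies on an almost planar disc in $\Sigma$ of radius $\rho^2/2$. These discs cannot cross. Hence, in adapted coordinates, $\Sigma\cap B_\rho$ is covered by finitely many disjoint zero graphs $s=h_j(x')$ over $\{|x'|\le\rho\}$, with
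$$|\nabla h_j|\le C/\rho,\qquad|\nabla^2h_j|\le C\rho^{-8}.$$
Consecutive graphs have opposite orientations. We call the numbers $h_j(0)\ne0$ the *heights* at $z$.

For $\varphi\ge0$ on $\Sigma$ put $\varphi^*(z)=\sup_{y\in\Sigma}\langle y-z\rangle^{-2n}\varphi(y)$. Note that $\varphi^{**}=\varphi^*$.

**Lemma 3.1.** *We have $E\le CD^*$ on $\Sigma$. If $D^*(z)\le\varepsilon$ with $\varepsilon$ small, then with $M=4n+20$,*
$$w\le C\big(\varepsilon\langle x\rangle^M+E(z)\cosh\kappa s\big).$$

*Proof.* The first claim is trivial unless $D^*(z)$ is small, so assume $D^*(z)\le\varepsilon$. Then $z$ is $\rho$-flat with $\rho=\varepsilon^{-1/M}$. Let $\ell$ be the minimum of $\rho/4$ and the moduli of the heights. Then $\min(t,\rho/4)=\ell+O(1)$. We use $\int Y(x',s)\,dx'=e^{-\kappa|s|}/2\kappa$.

If $t\ge\sqrt\rho$, then $E\le\varepsilon$. Otherwise there is an oppositely oriented graph at height $\pm\ell$, and $F\ge c$ in its unit neighborhood. So $\varepsilon\ge Y*F(0)\ge ce^{-\kappa\ell}\ge cE$.

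For the upper bound fix a large $s_0$. We estimate $F$ in three regions.

* Outside $B_{\rho/4}$ we have $F\le6\le C\varepsilon\langle x\rangle^M$.
* In $B_{\rho/4}\cap\{|s|\le s_0\}$, integrate (2.5) along the central graph. This gives $F\le C(D+|p-e_n|^2)\le C_{s_0}\varepsilon\langle x\rangle^M$.
* In the rest of $B_{\rho/4}$ we have $\operatorname{dist}(x,\Sigma)\ge\min(|s|,\ell-|s|)-C$. By (2.2), $F\le3qw\le Ce^{-|s|}w+Ce^{-2(\ell-|s|)_+}$.

Let $B=\varepsilon\langle x\rangle^M+e^{-\kappa\ell}\cosh\kappa s$ and $\lambda=\sup w/B<\infty$. Convolving these bounds with $Y$ gives $\lambda\le C_{s_0}+Ce^{-s_0}\lambda$, so $\lambda\le C$.

If $\ell<\rho/4$, then $e^{-\kappa\ell}\le E$. If $\ell=\rho/4$, use $w\le2$ and $\min(2,e^{-\kappa\ell}\cosh\kappa s)\le C\varepsilon\langle x\rangle^M$. ∎

**Lemma 3.2.** *For each $\eta>0$ there is $C_\eta$ such that, at zeros with $D^*\le1/C_\eta$,*
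$$|\nabla H|\le\eta D^*,\qquad D\le C_\eta\big(\|a\|^2_{L^4(\Sigma\cap B_1(z))}+E\big)+\eta D^*.$$

*Proof.* Apply Lemma 2.1 to a sequence of counterexamples, with $\varepsilon_j=D^*(z_j)$. The function $\Phi(x',0)$ grows at most polynomially, so only modes with $\zeta=0$ occur. Thus $\Phi_s(x',0)$ is constant, which proves the first inequality.

If the second fails, then $\Phi(0)\ge\eta$, $E=o(\varepsilon_j)$, and $\nabla V=0$ on a disc. So $V\equiv0$ and $\mathcal L_0W=0$. By Lemma 3.1, $W$ grows at most polynomially. Since $2-G\ge1$, this forces $W=0$, a contradiction. ∎

Where $D^*$ is not small, (3.1) gives a zero of bounded reach at bounded distance. Taking $\eta=\frac12$ and applying $*$, we obtain
$$D^*\le C\big((1+t)^{-2}\big)^*\quad\text{on }\Sigma.\tag{3.3}$$

**Lemma 3.3.** *There is $c>0$ such that $t(z)\ge1/c$ implies $t\ge ct(z)$ on $\Sigma\cap B_{ct(z)}(z)$.*

*Proof.* Otherwise there are solutions, zeros $z_j,y_j$, and radii $r_j$ with
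$$1+|y_j-z_j|+t(y_j)\ll r_j\ll t(z_j).$$

*Step 1: $\limsup\Theta(z_j,r_j)\le1$.* If not, then $\Theta(z_j,s_j)=\theta\in(1,2)$ for some $s_j\le r_j$. Since $D(z_j)\to0$, we have $s_j\to\infty$. Rescale by $s_j$. The zeros converge locally into $\{x_n=0\}$, and by (2.2) the energy away from this plane tends to zero.

The tensor $T=e\,\mathrm{Id}-\nabla u\otimes\nabla u$ is divergence free. By Modica's inequality it is a nonnegative combination, of total weight comparable to $e$, of projections $\pi$ onto hyperplanes. Put $\phi=4-|x'|^2+(2m+1)x_n^2$.

* If $|\pi e_n|^2\ge\frac12$, then $\pi:\nabla^2\phi\ge1$.
* Otherwise $|\pi\nabla\phi|\ge\frac12$ for $|x'|\ge\frac12$ and small $|x_n|$.

So for a large fixed $k$ we have $T:\nabla^2(\phi_+^k)\ge c\,e\,\phi_+^{k-1}$ near the plane, when $|x'|\ge\frac12$. Test $\operatorname{div}T=0$ with the gradient of $\phi_+^k$, cut off in $x_n$. This bounds the energy in $B_{3/2}$ by $C$ times the energy in $B_1$, plus $o(1)$. By [HT] and the constancy theorem, the limit is an integer multiple of the plane. This contradicts $\theta\in(1,2)$.

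*Step 2.* By point picking there are $k_j\to\infty$ and zeros $y_j'$, with $|y_j'-z_j|=o(r_j)$, such that $\ell_j=1+t(y_j')=o(r_j)$ and $1+t\ge\ell_j/2$ on $\Sigma\cap B_{k_j\ell_j}(y_j')$. By Step 1 and monotonicity, $\limsup\Theta(y_j',r\ell_j)\le1$ for every $r$.

If $\ell_j$ is bounded, the translated solutions subconverge to a planar transition by [Wa]. Then $t(y_j')\to\infty$ by (3.1), a contradiction.

If $\ell_j\to\infty$, rescale by $\ell_j$. The zero sets have two-sided tangent balls of uniform size. By (3.3) and (2.5), their mean curvatures tend to zero and are uniformly Lipschitz. So they subconverge in $C^2_{\rm loc}$, with multiplicity one, to a properly embedded minimal hypersurface with area ratios at most one. This is a hyperplane. Hence $t(y_j')/\ell_j\to\infty$, again a contradiction. ∎

Decreasing $c$ and using (3.3), we conclude that for large $t(z)$,
$$\Sigma\cap B_{ct(z)}(z)\ \text{is a single graph, on which }D^*\le C/t(z)^2.\tag{3.4}$$

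**Lemma 3.4.** *Uniformly as $t\to\infty$, we have $t^2|\nabla H|+t^3|\nabla^2H|\to0$.*

*Proof.* The first term tends to zero by Lemma 3.2 and (3.4). Take a sequence with $T=t(z_j)\to\infty$. In this proof $O(T^{-k})$ denotes a function which, together with each of its derivatives, is bounded by $CT^{-k}\langle x\rangle^C$. Such bounds need only be checked for $|x|\le\sqrt T$, where $\Sigma$ is a graph $s=h(x')=O(T^{-1})$. Lemma 3.1, the bound $w\le2$, and (2.4) give $w=O(T^{-2})$.

Apply Lemma 2.1 with $\varepsilon=T^{-2}$. Since $a\le C/T$, the harmonic field $V$ is linear: $V=A_\infty x'$. The limit $W$ has polynomial growth, so it is determined by $A_\infty$. Write $u=g(s-h)+\psi$. Then $\psi=0$ on the graph, and
$$\kappa\psi_s=-(u+g(s-h))\psi-w .$$
The coefficient $u+g(s-h)$ has the sign of $s-h$. So $\psi=O(T^{-2})$, and $\lim T^2\psi$ is determined by $A_\infty$.

Let $\hat u(x',s)=-u(x',-s)$, and let $\hat q,\hat w$ be the reflections of $q,w$. By (2.3),
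$$(-\Delta+2-q)(w-\hat w)=(q-\hat q)\hat w+w^2-\hat w^2+2\nabla'(u+\hat u)\cdot\nabla'(u-\hat u).$$
Here $u-\hat u=-2hg'+O(T^{-2})$ and $\nabla'(u+\hat u)=O(T^{-2})$. So the right side is $O(T^{-3})$, and its normalized limit is determined by $A_\infty$. Since $2-q\ge1$, the same is true of $w-\hat w$.

At the origin, $|p|H=w_s=\frac12(w-\hat w)_s$. Thus $\lim T^3H(z_j)$ depends only on $A_\infty$. At zeros within bounded distance of $z_j$ the tensor $TA$ has the same limit, hence so does $T^3H$.

On the graph, $w_s=-U_{ss}=\nu_n^2|p|H+O(T^{-3})$, and $w_s(x',h)=w_s(x',0)+O(T^{-3})=O(T^{-3})$. So $T^3H$ is locally bounded in $C^3$ and converges to a constant. Therefore $T^3\nabla^2H\to0$. ∎

**Proposition 3.5.** *There are $c_0,t_*>0$ such that on $\{t>t_*\}$, in the sense of distributions,*
$$\Delta_\Sigma\log t\le(1+\epsilon_0)a^2\mathbf 1_{\{at\ge c_0\}}+\frac{|H|+H^\sharp}t .\tag{3.5}$$
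*Here $0\le H^\sharp\le C/t$. On $\{H^\sharp>0\}$ there is a measurable map $z\mapsto y(z)\in\Sigma$ with $t(y)\le t(z)=|y-z|$, $D(y)\le C/t(z)$, and*
$$\int H^\sharp(z)\,\varphi(y(z))\,dz\le(1+\epsilon_0)\int|H|\varphi\qquad(\varphi\ge0).\tag{3.6}$$

*Proof.* By semiconcavity it suffices to work at points where $t$ is twice differentiable, using upper barriers. If the infimum is attained at $y$, put $\ell=|y-z|$ and $\mathbf e=(y-z)/\ell$. Orient $\Sigma$ at $z$ by $N$ so that $\mu=N\cdot\mathbf e>0$, and put $b=\mathbf e-\mu N$. Let $N'$ be the inner normal at $y$ of the zero-free domain, and $H'=H_{N'}(y)$. By Lemma 2.3, $H'\le o(1/t)$.

Move $z$ and $y$ along geodesics with velocities $v$ and $Ov$, where $O:T_z\Sigma\to T_y\Sigma$ is an isometry, and sum over an orthonormal basis of vectors $v$. Recall that $\Delta_\Sigma N=\nabla H_N-a^2N$.

*Case 1: $\mu<1-\delta_1$.* Here $r=t/2\gamma$ satisfies $2rN\cdot(y-z)=|y-z|^2$, and $N'=N-2\mu\mathbf e$. Let $O$ be the reflection in $\mathbf e^\perp$, and put $X=rA_Nb$, so that $|X|\le|b|$. Differentiating twice gives $\nabla r=-(b+X)/\mu$ and
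$$\Delta\log r\le a^2-\frac{|b|^2-|X|^2}{r^2\mu^2}+\frac{H'-(1-2\mu^2)H_N-(y-z)\cdot\nabla H_N}{2r\mu^2}.$$
The last term is at most $o(t^{-2})$. For $\mu\ge c$ this follows from Lemmas 2.3 and 3.4 and (3.4). For $\mu<c$, the point $y$ lies on the graph (3.4), and it follows from Taylor's formula and Lemma 3.4, since $\ell=2r\mu$. If $at\ge c_0$, this error is at most $\epsilon_0a^2$. If $at<c_0$, the middle term makes the right side negative.

*Case 2: $\mu\ge1-\delta_1$.* Now $N'$ is opposite to $\Gamma\mathbf e+\Gamma'(N-\mu\mathbf e)$. Let $O$ be the least rotation taking $N$ to $-N'$. Then $Ov-v=O(|b|)$, and its component orthogonal to $\mathbf e$ is $O(|b|^2)$. Hence
$$\dot\ell=O(|b|),\qquad\dot{\mathbf e}=O(|b|^2/t),\qquad\dot\mu=O(a|b|+|b|^3/t).$$
Differentiating $\ell\Gamma(\mu)$ gives $\nabla t=-(\Gamma-\mu\Gamma')b+\ell\Gamma'A_Nb$ and
$$\Delta t\le|\Gamma\mathbf e+\Gamma'(N-\mu\mathbf e)|(H'_++|H|)+\frac{C|b|^4}t+|\Gamma'|\big(ta^2+t|\nabla H|+Ca|b|^2\big)+C|\Gamma''||b|^2ta^2 .$$

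Suppose $\mu<1-\delta_2$. Then $\delta_2\le|b|^2\le2\delta_1$, and
$$\Delta t\le(1+C\sqrt{\delta_1})ta^2+C\sqrt{\delta_1}\,|b|^2/t+o(1/t).$$
This gives (3.5) when $at\ge\frac12$. When $at<\frac12$ we have $|\nabla t|\ge|b|$, and (3.5) follows if $c_0$ is small in terms of $\delta_2$.

Suppose $\mu\ge1-\delta_2$. Then $|\nabla t|=|b|$, so $\Delta\log t\le(|H|+H'_+)/t$. Select such a contact $y(z)$ measurably wherever one exists, and put $H^\sharp=H'_+$. Put $H^\sharp=0$ elsewhere.

*Case 3: the infimum is not attained.* For one orientation, $S=-A_N$ has top eigenvalue $1/r$, and all its eigenvalues lie in $[-1/r,1/r]$. Along a geodesic in a top eigendirection $v$, with signed length $\ell$,
$$\frac1r\ge\frac{2N\cdot(y-z)}{|y-z|^2}=\frac1r+\frac\ell3\nabla S(v,v,v)+O(\ell^2).$$
So the symmetric tensor $\nabla S$ vanishes on the top eigenspace. Extend $v$ by the first-order perturbation formula for eigenvectors. Then $\lambda=S(v,v)$ is a lower barrier for $1/r$. The eigenvalue gaps are at most $2/r$, so Codazzi's equation gives $\Delta\lambda\ge(\Delta S)(v,v)+r|\nabla\lambda|^2$. Simons' identity now yields
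$$\Delta\log r\le a^2+r|\nabla^2H|+|H|/r=a^2+o(t^{-2}).$$
Since $at\ge1$, this gives (3.5).

*Proof of (3.6).* Where $H^\sharp>0$ we have $z=y+\ell N'$ with $\ell=t(z)$. The reverse chord gives $t(y)\le\ell$. The point $y$ determines $N'$, by the sign of the mean curvature, and then determines $z$ as the first zero on that ray. Since $y$ locally minimizes the distance to $z$, we have $\mathrm{Id}+\ell A_{N'}\ge0$. The Jacobian of $y\mapsto z$ is therefore
$$\mu^{-1}\det(\mathrm{Id}+\ell A_{N'})\le\mu^{-1}(1+\ell H'/m)^m\le1+\epsilon_0 .$$
Apply the area formula in countably many charts. ∎

## 4. Stability on the zero set

From now on $u$ has finite index, so it is stable outside a ball. A partition of unity gives $\mathcal Q(\varphi)\ge-\int\mathfrak c\,\varphi^2$ for all test functions, where $\mathfrak c=C_ue^{-|x|}$.

Let $d$ be the distance to the *bad set* $\Sigma\setminus\Sigma_\delta$. For $x_0\in\mathbb R^n$ and large $R$ put
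$$\chi=(1+|x-x_0|^2/R^2)^{-n/2},\qquad\mathsf B=\int_{\{d\le1\}}\chi^2\,dx .$$
Surface integrals are over $\Sigma_\delta$. The decay of $\chi$ justifies using it in test functions.

**Proposition 4.1.** *Let $\delta$ be small.*

*(i) For compactly supported Lipschitz $\psi$ on $\Sigma_\delta$,*
$$(1-\epsilon_0)\int\frac{a^2+I}2\psi^2\le\int|\nabla\psi|^2+\int\mathfrak c\,\psi^2.$$

*(ii) There is $\Lambda$ such that, for large $R$ and every $f:\Sigma_\delta\to[0,1]$ with bounded gradient and $f=1$ on $\{d\le5\Lambda\}$,*
$$c\delta\,\mathsf B+(1-\epsilon_0)\int_{\{d>4\Lambda\}}\frac{a^2+I}2f^2\chi^2\le(1+\epsilon_0)\int|\nabla f|^2\chi^2+\frac C{R^2}\int f^2\chi^2+C_u .$$

*Proof.* On $\{(z,s):z\in\Sigma_\delta,\ |s|<2D(z)^{-1/8}\}$ the map $x=z+s\nu$ is a local diffeomorphism. Its Jacobian is $J=\det(\mathrm{Id}+sA)$, and $|s|a\le CD^{3/8}$. Given a function $\varphi$ on this set, let $\bar\varphi(x)=(\sum\varphi^2)^{1/2}$, summed over the preimages of $x$. Then $|\nabla\bar\varphi|^2\le\sum|\nabla\varphi|^2$. Integration by parts gives
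$$\mathcal Q(\overline{G\varphi})\le\iint\big(G^2|\nabla\varphi|^2J-\mathcal V\varphi^2\big)\,ds\,dz,\qquad\mathcal V=GG'J_s+3(q-G)G^2J.\tag{4.1}$$

Let $\beta$ be an even cutoff function of $sD(z)^{1/8}$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. We have $J_s=H-sa^2+O(D^{3/2}\langle s\rangle^2)$, so $\int GG'J_s\beta^2\,ds=\frac\sigma2a^2+o(D)$.

Next, $q\ge G$ because $|U|\le|s|$. On a fixed interval $|s|\le P'$,
$$q-G\ge\tfrac12|G'|\,\Big|\int_0^sD\Big|-CD(z)^2 .$$
So the second part of $\mathcal V$ contributes at least $\frac12\int_{-P}^P(G^3-G(P')^3)D-o(D)$ on this interval. Choose $P'$ large. Then for every weight $\varpi(s)\ge0$,
$$\int\mathcal V\beta^2\varpi\,ds\ge\Big(1-\frac{\epsilon_0}2\Big)\sigma\frac{a^2+I}2\varpi(0)-CD\int e^{-2|s|}|\varpi(s)-\varpi(0)|\,ds.\tag{4.2}$$
Gradient terms supported where $\nabla\beta\ne0$ are $o(D)$, by the decay of $G$. Taking $\varphi=\beta\psi$ proves (i).

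For (ii), let $\theta(x)$ be a function of $d/\Lambda$ increasing from $0$ at $d=2\Lambda$ to $\pi/2$ at $d=3\Lambda$. Let $\varrho(z)$ increase from $0$ at $d=\Lambda/2$ to $1$ at $d=\Lambda$. Test with $(\phi_0^2+\bar\phi_1^2)^{1/2}$, where
$$\phi_0=q\chi\cos\theta,\qquad\phi_1=G\beta\varrho(z)f(z)\,(\chi\sin\theta)(x).$$
By (2.1), $\mathcal Q(\phi_0)=\int q^2|\nabla(\chi\cos\theta)|^2-\int q^3D\chi^2\cos^2\theta$. Put $\mathsf S=\int_{\{\Lambda\le d\le4\Lambda\}}D\chi^2$ and $s_\Lambda=(n+1)\log\Lambda$.

*Deep terms.* Consider terms supported where $|s|\ge s_\Lambda$ and $d(z)\le3\Lambda+|s|$, or where $d(x)\le3\Lambda$ and $\operatorname{dist}(x,\Sigma)\ge s_\Lambda$. By covering, they total at most $C\mathsf B\int_{s_\Lambda}^\infty(\Lambda+s)^ne^{-s}ds\le C\mathsf B/\Lambda$ for $R\ge\Lambda$. They include all terms with $\nabla\varrho\neq0$, and all terms where both $\nabla f$ and $\nabla\theta$ are nonzero.

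*The gain.* By (2.5) and (4.2), the negative terms amount, up to deep terms, to at least
$$c\delta\,\mathsf B+c\,\mathsf S+(1-\epsilon_0)\sigma\int_{\{d>4\Lambda\}}\frac{a^2+I}2f^2\chi^2 .$$
The terms with $\nabla f$ and $\nabla\chi$ give the right side of (ii), plus $C_\Lambda R^{-2}\mathsf B$.

*Terms with $\nabla\theta$.* Call $(z,s)$ *accurate* if $D(z)e^{(2\kappa+2\xi)|s|}\le c_\xi$, where $\xi=1/(16(n+1))$ and $c_\xi$ is small. By (2.7), an accurate preimage of $x$ has $z$ close to $x-U(x)p(x)$. The normal map is injective over a unit patch at this depth, so $x$ has at most one accurate preimage.

At an accurate preimage that is not deep, $\beta=\varrho=f=1$. Since $G\le q$, taking the root of the sum of squares saves at least
$$\frac{|\phi_0\nabla\phi_1-\phi_1\nabla\phi_0|^2}{\phi_0^2+\phi_1^2}\ge\chi^2G^2\big(|\nabla\theta|^2-|\nabla\theta||\nabla\log(G/q)|\big).$$
The two gradient terms sum to at most $q^2(|\nabla\chi|^2+\chi^2|\nabla\theta|^2)$. By (2.7), the net cost of $\nabla\theta$ is at most $C\Lambda^{-1}\chi^2D(z)e^{\xi|s|}$.

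At every other preimage, $G^2\le CD(z)e^{2\xi|s|}$. If $x$ has no accurate preimage, parametrize it by a nearest zero; then (2.2) gives $q^2\le CD(z)e^{4\xi|s|}$. By the area formula, the total cost of $\nabla\theta$ outside the deep terms is at most
$$C\Lambda^{-1}s_\Lambda^ne^{4\xi s_\Lambda}\mathsf S\le C\Lambda^{-1/2}\mathsf S.$$
Choose $\Lambda$ large, and then $R$ large. ∎

## 5. The fourth-moment estimate

**Theorem 5.1.** *There is $\delta=\delta(n)>0$ such that, for all $x_0$ and all $R\ge R_u$,*
$$\int_{\Sigma_\delta\cap B_R(x_0)}\big(D^2+|\nabla A|^2\big)+\big|\{d\le1\}\cap B_R(x_0)\big|\le C(n)K(R)R^{m-4}.$$

*Proof.* Put
$$\mathsf A=\int(a^4+|\nabla A|^2)\chi^2,\qquad\mathsf D=\int(D^*)^2\chi^2,\qquad\mathsf V=R^{-4}\int\chi^2\le CK(R)R^{m-4}.$$

*Step 1.* By (2.5) and Fubini's theorem, $\mathsf D\le C\int D^2\chi^2+C\mathsf B$. Once $\delta\le1/C_\eta$, the set where Lemma 3.2 does not apply lies within bounded distance of the bad set. Using that lemma with a fixed small $\eta$, we get
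$$\mathsf D\le C_1\Big(\mathsf A+\int DE\chi^2\Big)+C\mathsf B,$$
with $C_1$ independent of $\delta$.

We next argue as in [SSY], with $\zeta=\chi\min(1,(d-1)_+)$. Simons' identity gives
$$\int|\nabla A|^2\zeta^2\le\int\big(a^4+|\nabla H|^2+|H|a^3\big)\zeta^2+C\int a|\nabla A|\zeta|\nabla\zeta| .$$
Proposition 4.1(i) and Lemma 2.2 give $(1-\epsilon_0)^2\int a^4\zeta^2\le\int|\nabla(a\zeta)|^2+C_u$. The refined Kato inequality reads $|\nabla a|^2\le\frac{m+1}{m+2}|\nabla A|^2+C|\nabla H|^2$. For small $\epsilon_0$ these combine to give
$$\mathsf A\le C\int(|\nabla H|^2+H^4)\chi^2+C(\mathsf B+\mathsf V)+C_u .$$
By Lemma 3.2 and $H^4\le C\delta^2D^2$, the first term is at most $\mathsf D/(2C_1)+C\mathsf B$ when $\delta$ is small. Fix such a $\delta$, and then fix $\Lambda$. We obtain
$$\mathsf A+\mathsf D\le C\Big(\mathsf B+\int DE\chi^2+\mathsf V\Big)+C_u.\tag{5.1}$$

*Step 2: a profile.* By (3.1) and (2.5), we can choose $t_1>2t_*$ so that $t(z)\ge t_1/2$ forces $d>5\Lambda$ at both $z$ and $y(z)$. For small $\lambda>0$ define a continuous function $f$ by
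$$f=1\ \text{on }[0,t_1],\qquad-tf'=\min\big(\lambda,\tfrac74f\big)\ \text{on }[t_1,t_3],\qquad f'=-\tfrac\kappa2f\ \text{on }[t_3,\infty).$$
Put $\Pi(t)=\int_t^\infty rf'(r)^2dr$. The middle piece is eventually a multiple of $t^{-7/4}$. Choose $t_2$ in that range with $t_2^3f(t_2)^2\le\lambda$. Then choose $t_3>t_2$ so large that
$$\Pi(t_3)=\tfrac14(\kappa t_3+1)f(t_3)^2\le\min\big(\lambda,f(t_2)^2/40\big).$$
The middle piece contributes at most $\min(\lambda,\frac78f^2)$ to $\Pi$. Hence
$$\Pi\le2\lambda,\quad\Pi\le\big(\tfrac\kappa4t+2\big)f^2,\quad\Pi\le0.9f^2\ (t\le t_2),\quad t^2\Pi\le C\lambda\ (t\ge t_2).\tag{5.2}$$
Also $E\le f(t)^2\le C_fE$.

*Step 3.* Let $\zeta(t)$ increase from $0$ to $1$ on $[t_1/2,t_1]$. Test (3.5) with $\Pi(t)\zeta(t)\chi^2$. The derivative of $\Pi$ produces $\int|\nabla f(t)|^2\chi^2$. The remaining terms are treated as follows.

* On $\{t_1/2\le t\le t_1\}$, the derivatives of $\zeta$ and $\chi$ cost at most $C(t_1)\lambda\int_{\{d>4\Lambda\}} Df^2\chi^2$, by (3.1) and (3.2).
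* On $\{t>t_1\}$ we have $\Pi/t\le C_ff|f'|$. So the derivative of $\chi$ costs at most $\epsilon_0\int|\nabla f|^2\chi^2+C_fR^{-2}\int f^2\chi^2$.
* Since $\Pi/t$ is nonincreasing, (3.6) transfers the $H^\sharp$ term on $\{t\le\sqrt R\}$ to the point $y$. There $\chi(z)^2\le(1+\epsilon_0)\chi(y)^2$. The part with $t>\sqrt R$ is at most $C_f\mathsf V$.

Up to these errors,
$$\int|\nabla f|^2\chi^2\le(1+C\epsilon_0)\int_{\{d>4\Lambda\}}\Big(\Pi a^2\mathbf 1_{\{at\ge c_0\}}+\frac{2\Pi}t|H|\Big)\chi^2 .$$
By (5.2) and Lemma 2.2, the bracket is at most
$$(0.9a^2+CI/t)f^2\quad(t\le t_2),\qquad C\lambda a^4+(0.425+C/t)If^2\quad(t>t_2).$$
By (3.1), $t$ is large on $\Sigma_\delta$. Also $(1-\epsilon_0)a^2\le I$. So in both ranges the gain $\frac12(a^2+I)f^2$ of Proposition 4.1(ii) exceeds these terms, apart from $C\lambda a^4$, by at least $If^2/20$. For small $\lambda$ we conclude that
$$\mathsf B+\int DE\chi^2\le C\lambda\mathsf A+C_fR^{-2}\int E\chi^2+C_f\mathsf V+C_u,$$
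with $C$ independent of $\lambda$. Fix $\lambda$ small. By Lemma 3.1 and Young's inequality, $C_fR^{-2}\int E\chi^2\le\lambda\mathsf D+C\mathsf V$. Together with (5.1), this gives $\mathsf A+\mathsf D+\mathsf B\le C\mathsf V+C_u$. Finally $C_u\le R^{m-4}$ for $R\ge R_u$, because $m\ge5$. ∎

## 6. Counting layers

This section uses only the following properties of $\Sigma'=\Sigma_\delta$, together with the monotonicity of $K$ and the bound $K(\lambda r)\le C\lambda K(r)$. Put $\mathfrak m=a^4+|\nabla A|^2+D^2+\mathfrak c$.

* **(H1)** The set $\{D\le\delta/2\}$ is closed in $\mathbb R^n$, and $|H|+|\nabla D|\le CD$. If $y,z\in\Sigma'$ and $|y-z|\le2$, then $|\nu(y)\cdot(z-y)|\le|z-y|/2$.
* **(H2)** $\mathcal H^m(\Sigma'\cap B_r(x))\le CK(r)r^m$ for $r\ge1$.
* **(H3)** $\int(a^2+D)\psi^2\le C\int(|\nabla\psi|^2+\mathfrak c\,\psi^2)$ for compactly supported Lipschitz $\psi$.
* **(H4)** $\int_{\Sigma'\cap B_r(x_0)}\mathfrak m\le CK(r)r^{m-4}$ for $r\ge R_u$.

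By taking roots of sums of squares over preimages, (H3) also holds on any manifold that maps to $\Sigma'$ by a local diffeomorphism of bounded distortion.

Let $\eta_0>0$ be a small constant, let $L$ be large, and let $1/L\le\eta\le\eta_0$. For $\omega\in B_\eta\subset\mathbb R^n$, a *foot* of $z\in\Sigma'$ is a triple $(y,N,s)$ with $y\in\Sigma'$, $N=\pm\nu(y)$, $s>0$, and
$$z=y+s(N+\omega),\qquad s\big(a(y)+D(y)+D(z)\big)<\eta^2.\tag{6.1}$$
By (H1), $s\ge1$. We will average over $\omega$ in order to control how many points share a foot.

The differential of $(y,s)\mapsto y+s(N+\omega)$ is close to an isometry. So the pairs consisting of a point and one of its feet form a manifold $\mathcal P$, and $z:\mathcal P\to\Sigma'$ is a local diffeomorphism. Give $\mathcal P$ the pulled-back metric.

Let $\chi_0$ be a smooth cutoff equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Define
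$$\tau=(s/L)^{1-\eta},\qquad\zeta=\chi_0\Big(\frac{s(a(y)+D(y)+D(z))}{\eta^2}\Big)\chi_0\Big(\frac s{L^3}\Big),\qquad Z(z)=\sum_{\text{feet of }z}\zeta^2e^{-\tau}.$$
The part of $\operatorname{supp}\zeta$ over a bounded set is compact. So the sum is finite and $Z$ is locally Lipschitz.

**Lemma 6.1.** *For compactly supported Lipschitz $\psi$ on $\mathcal P$,*
$$\int_{\mathcal P}\psi^2\Delta\tau\le CL^{\eta-1}\int_{\mathcal P}|\nabla\psi|^2+C\int_{\mathcal P}(\mathfrak c(y)+\mathfrak c(z))\psi^2 .$$

*Proof.* Let $r$ be the distance to a small patch of $\Sigma'$ around $y$. Locally, $s$ extends to $\mathbb R^n$ by the equation $r(x-s\omega)=s$. With $\lambda=(1+\omega\cdot N)^{-1}$, its ambient derivatives are
$$\partial_vs=\lambda N\cdot v,\qquad\partial^2_{vv}s=\lambda\nabla^2r(v-\omega\partial_vs,\,v-\omega\partial_vs).$$
The Hessian $\nabla^2r$ annihilates $N$ and equals $A_N(\mathrm{Id}+sA_N)^{-1}$ on $N^\perp$. Its trace is at most $|H(y)|-\frac s2a(y)^2$.

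Let $\theta$ be the length of the projection of $N$ onto $T_z\Sigma'$, so that $|\nabla s|=\lambda\theta$ on $\mathcal P$. Taking the trace over $T_z\Sigma'$ gives
$$\Delta s\le C\big(|H(y)|+|H(z)|\big)-\tfrac s3a(y)^2+Ca(y)(\theta^2+\eta\theta).$$
Since $a(y)\le\eta^2/s$, the last two terms sum to at most $C\eta^2|\nabla s|^2/s$. Therefore
$$\Delta\tau\le\tau'\Big(CD(y)+CD(z)-\frac\eta{2s}|\nabla s|^2\Big),\qquad\tau'=(1-\eta)L^{\eta-1}s^{-\eta}\le L^{\eta-1}.\tag{6.2}$$

The term with $D(z)$ is bounded by (H3). For the term with $D(y)$, let $\vartheta$ be a cutoff function of $\theta$, equal to $1$ for $\theta\le\frac14$ and to $0$ for $\theta\ge\frac12$. Near $\operatorname{supp}\vartheta$ the map $y$ is a local diffeomorphism of bounded distortion, so (H3) applies through $y$ to $\psi\vartheta$. Here
$$|\nabla\vartheta|^2\le C\big(a(z)^2+a(y)^2\big)\mathbf 1_{\{\theta\ge1/4\}},$$
and the term with $a(z)^2$ is again bounded by (H3). What remains is supported in $\{\theta\ge\frac14\}$ and is at most
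$$C\tau'D(y)+CL^{\eta-1}a(y)^2\le C\tau'\eta^2/s .$$
This is absorbed by the negative term in (6.2). ∎

Let $\mathbb E$ denote the average over $\omega\in B_\eta$. For fixed $z$, the map $(y,s)\mapsto\omega=(z-y)/s-N$ has Jacobian comparable to $s^{-n}$. So, for $\varphi\ge0$ supported where the inequality in (6.1) holds,
$$\mathbb E\sum_{\text{feet of }z}\varphi\ \asymp\ \eta^{-n}\sum_{N=\pm\nu}\int_{\Sigma'}\int_1^\infty\varphi\,\mathbf 1_{\{|z-y-sN|<\eta s\}}\,\frac{ds}{s^n}\,dy.\tag{6.3}$$
In particular $\mathbb EZ\le L^C$ at every point.

Let $Q\ge1$ and $k=c_1L^{1-\eta}$, where $c_1>0$ is a small constant independent of $Q$. Define a convex function $\Psi$ by
$$\Psi(0)=0,\qquad\Psi'(Z)=\frac1{\log2}\int_{2Q}^{4Q}\min(1,Z/\lambda)^k\,\frac{d\lambda}\lambda .$$
It satisfies
$$\begin{gathered}\Psi'\le1,\qquad Z\Psi''\le\min(2,k\Psi'),\qquad Z\Psi'\le(k+1)\Psi,\\ Z-4Q\le\Psi\le Z,\qquad\Psi\le2^{-k}Q\ \text{ on }[0,Q].\end{gathered}\tag{6.4}$$
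Put
$$\mathcal M(r)=r^{-m}\,\mathbb E\int_{\Sigma'\cap B_r(x_0)}\Psi(Z).$$

**Proposition 6.2 (stacks persist).** *If $R\ge\max(L,R_u)$ and $3R\le S\le e^L$, then*
$$\mathcal M(2R)\le C(S/R)^{1/2}\mathcal M(2S)+C\eta^{-n-8}K(L)K(R)(L/R)^2+e^{-L}.$$

*Proof.* Put $\rho=(R^2+|z-x_0|^2)^{1/2}$, $\alpha=m-\frac52$ and $\phi=\rho^{-\alpha}\chi_0(\rho/4S)^2$. Let $\Xi=\Psi'(Z)\phi$ on $\Sigma'$, and $\psi=\sqrt\Xi\,\zeta e^{-\tau/2}$ on $\mathcal P$. Integration by parts on $\mathcal P$ gives
$$\int\Psi''|\nabla Z|^2\phi+\int\nabla\Psi(Z)\cdot\nabla\phi=\int_{\mathcal P}\psi^2(\Delta\tau-|\nabla\tau|^2)+2\int_{\mathcal P}\zeta e^{-\tau}\nabla\zeta\cdot(\Xi\nabla\tau+\nabla\Xi).\tag{6.5}$$
By (6.4),
$$\int_{\mathcal P}|\nabla\psi|^2\le Ck\int\Big(\Psi''|\nabla Z|^2\phi+\Psi\frac{|\nabla\phi|^2}\phi\Big)+C\int_{\mathcal P}\big(\psi^2|\nabla\tau|^2+\phi e^{-\tau}|\nabla\zeta|^2\big).$$
Insert this in Lemma 6.1, noting that $kL^{\eta-1}=c_1$ is small. In the last term of (6.5) use Young's inequality, $Z\Psi''\le2$, and
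$$\Big(\sum\zeta e^{-\tau}|\nabla\zeta|\Big)^2\le Z\sum e^{-\tau}|\nabla\zeta|^2 .$$
All terms containing $|\nabla Z|^2$ or $|\nabla\tau|^2$ are absorbed. We are left with
$$-\int\Psi(Z)\Delta\phi\le Cc_1\int\Psi(Z)\frac{|\nabla\phi|^2}\phi+C\,\mathrm{Err},\tag{6.6}$$
where
$$\mathrm{Err}=\int_{\operatorname{supp}\zeta\cap\{\rho\le2S\}}\rho^{-\alpha}e^{-\tau}\Big(|\nabla\zeta|^2+\rho^{-2}\mathbf 1_{\{\nabla\zeta\ne0\}}+\mathfrak m(y)+\mathfrak m(z)\Big).$$

For $\rho\le S$ we have
$$-\Delta\phi\ge\tfrac\alpha2\rho^{-\alpha-2}-C|H|\rho^{-\alpha-1}\ge\tfrac\alpha4\rho^{-\alpha-2}-CD^2\rho^{-\alpha}.$$
Since $\Psi\le Z$, the last term contributes at most $C\,\mathrm{Err}$. The terms from $S\le\rho\le2S$ are bounded in the same way. For small $c_1$, averaging (6.6) gives
$$R^{1/2}\mathcal M(2R)\le CS^{1/2}\mathcal M(2S)+C\,\mathbb E\,\mathrm{Err}.$$

It remains to bound the error. Where the first factor of $\zeta$ varies, $a(y)+D(y)+D(z)\ge\eta^2/4s$. Hence
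$$|\nabla\zeta|^2+s^{-2}\mathbf 1_{\{\nabla\zeta\ne0\}}\le C\eta^{-8}s^2\big(\mathfrak m(y)+\mathfrak m(z)\big)+C\mathbf 1_{\{s\ge L^3/4\}}.$$
For $s\ge L^3/4$ we have $\tau\ge L^{3/2}$. Since $S\le e^L$, that part contributes $o(e^{-L})$.

For the rest use (6.3). By (H2), the points within distance $2s$ of a given $y$, or of a given $z$, have area at most $CK(s)s^m$. So the contribution is at most
$$C\eta^{-n-8}\int_1^\infty s^2e^{-\tau}\Big(1+\frac sR\Big)^{m+2}K(s)\frac{ds}s\cdot\int_{\Sigma'}\mathfrak m\,\rho^{-\alpha}.$$
The first integral is at most $CL^2K(L)$. By (H4), the second is at most
$$C\sum_{j\ge0}K(2^jR)(2^jR)^{-3/2}\le CK(R)R^{-3/2}.\qquad∎$$

**Lemma 6.3 (large area produces stacks).** *Let $\eta=\eta_0$, $K=K(R)$ and $L=R/\sqrt K$. Suppose that $\mathcal H^m(\Sigma'\cap B_{2R}(x_0))\ge cKR^m$. There is $K_0=K_0(n,Q)$ such that, if $K\ge K_0$ and $L,R$ are large, then*
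$$\mathcal M(2S)\ge S^{-1/2}\qquad\text{for }3R\le S\le e^L.$$

*Proof.* Let $\Sigma''$ be the part of $\Sigma'\cap B_{2R}(x_0)$ where $L(a+D)\le\eta^2/8$. By (H4), the remaining part has area at most $CL^4KR^{m-4}=CR^m/K$. So $\Sigma''$ has area at least $cKR^m$.

For a line $l$, let $\mathsf n(l)$ be the number of points of $l\cap\Sigma''$ at which the normal line makes an angle at most $\eta/2$ with $l$. Crofton's formula gives $\int\mathsf n\,dl\asymp KR^m$. The lines meeting $B_{2R}(x_0)$ have measure $CR^m$.

Cut each line, within the ball, into at most $CR/L$ segments of length $L/2$. By Cauchy–Schwarz, at least $c\,\mathsf n^2L/R-\mathsf n$ ordered pairs of distinct counted points lie in a common segment. Integrating over lines gives at least $(cK^{3/2}-CK)R^m$.

The measure that lines induce on pairs $(y,z)$ is at most $C|y-z|^{-m}dy\,dz$. For the counted pairs, $\zeta=1$ and $\tau\le1$ in (6.3), and the integral in $s$ there is at least $c|y-z|^{-m}$. Therefore
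$$\mathbb E\int_{B_{2R}(x_0)}Z\ge(cK^{3/2}-CK)R^m .$$
By (6.4), $\mathcal M(2R)\ge cK^{3/2}-CQK$. The error terms in Proposition 6.2 are at most $CK$, and the lemma follows. ∎

## 7. Proofs of the theorems

### Proof of Theorem A

Hypotheses (H1)–(H4) hold by (2.5), (2.6), Proposition 4.1(i) and Theorem 5.1.

Call a zero a *$Q$-point* if it is $L^4$-flat and has at least $Q$ heights in $[-L,L]$. Let $\mathcal S_Q(r)$ be $r^{-m}$ times the area of the $Q$-points in $B_r(x_0)$. We claim that, for $Q$ large, $L$ large in terms of $Q$, and $r\ge\max(L^{11},R_u)$,
$$\mathcal S_{40Q}(r)\le\mathcal M(r)\le L^C\big(\mathcal S_{cQ}(2r)+r^{-3}+2^{-k}r\big),\qquad\mathcal S_Q(r)\le L^Ce^{CL/Q}r^{-3}.\tag{7.1}$$
The constants here do not depend on $Q$ or $\eta$.

*First inequality.* At an $L^4$-flat point, a graph of height $h\ne0$ carries at most one foot with $\zeta\neq0$, and this foot has $|h|/2\le s\le2|h|$. If $|h|\le L$, the foot exists and has $\zeta=1$. The central graph carries none. So $Z\ge5Q$ at a $40Q$-point, and there $\Psi(Z)\ge1$.

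*Second inequality.* By Theorem 5.1, (2.5) and $K(r)\le Cr$, for $0<\lambda\le1$,
$$\Sigma\cap\{D\ge\lambda\}\cap B_{2r}(x_0)\ \text{ is covered by }C\lambda^{-2}r^{m-3}\text{ unit balls.}\tag{7.2}$$
So the points of $B_r(x_0)$ that are not $L^5$-flat have area at most $L^Cr^{m-3}$.

Suppose $z$ is $L^5$-flat and $Z(z)\ge Q$ for some $\omega$. Then $\sum e^{-\sqrt{|h|/2L}}\ge cQ$, summed over the heights with $|h|\le2L^3$. Hence some interval of length $L/2$ contains at least $cQ+1$ of these heights, after decreasing $c$. Thus a unit disc of $cQ$-points lies within distance $3L^3$ of $z$. The inequality now follows from $\mathbb E\Psi(Z)\le L^C$ and the last bound in (6.4).

*Third inequality.* At a $Q$-point, two of the graphs are within distance $CL/Q$ of each other. By (2.7), $D\ge ce^{-CL/Q}$ there. Apply (7.2). This proves (7.1).

Fix $Q=Q(n)$ large, to be specified below. Suppose that $\sup K>K_0(n,Q)$. Then $K=K(R)>K_0$ for all large $R$, and $L=R/\sqrt K\ge c\sqrt R\to\infty$. Choose $x_0$ with $\mathcal E(B_R(x_0))\ge KR^m/2$.

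By (2.2), a maximal $1$-separated subset of $\Sigma\cap B_{3R/2}(x_0)$ has at least $cKR^m$ points. By Theorem 5.1, at most $CKR^{m-4}$ of them have $d\le1$. Hence $\mathcal H^m(\Sigma'\cap B_{2R}(x_0))\ge cKR^m$.

*First stage.* Take $\eta=\eta_0$ and $S=L^\beta$, where $\beta=\beta(n)$ is large. Lemma 6.3 and (7.1) give
$$\mathcal S_{cQ}(4S)\ge L^{-C}S^{-1/2}.$$

*Second stage.* Keep $L$, but now take $\eta=1/\log L$ and replace $Q$ by $cQ/40$. Denote the new functional by $\mathcal M'$. For this choice $k=c_1L/\exp(1)$. Put $S'=2^{k/4}=e^{c_2L}$, where $c_2>0$ does not depend on $Q$. Apply Proposition 6.2 with radii $2S$ and $S'$. With (7.1), this gives
$$L^{-C}S^{-1/2}\le\mathcal M'(4S)\le C(S'/S)^{1/2}\mathcal M'(2S')+L^CS^{-1}.$$
For large $\beta$ the last term is absorbed. Using (7.1) again,
$$L^{-C}(S')^{-1/2}\le\mathcal M'(2S')\le L^Ce^{CL/Q}(S')^{-3}.$$
Choose $Q$ so that $C/Q\le c_2$. Then the last display fails for large $L$.

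Hence $K(R)\le K_0$ for all $R\ge1$, and $K_0$ depends only on $n$. For $R<1$ use $e\le\frac12$. ∎

### Proof of Theorem B

By [Si] we may assume $n\ge8$. Let $\mathcal C$ be the cone and $\Theta$ its density. Take $x_0=0$, $K\equiv\Theta$ and
$$\Sigma'=\mathcal C\cap\{|z|>r_0\},\qquad D(z)=\delta e^{r_0-|z|},\qquad\mathfrak c(z)=e^{r_0-|z|}.$$
If $r_0$ is large, (H1) holds. The monotonicity formula gives (H2), and stability gives (H3). The estimate of [SSY] gives (H4); the vertex can be cut off because $m>4$. In each case the constant $C$ depends only on $n$.

Suppose $\Theta\ge K_0(n,1)$. Lemma 6.3 with $Q=1$ gives $\mathcal M(2S)\ge S^{-1/2}$ for $S=e^L$ and all large $L$. On the other hand, the link is compact and embedded. So outside $B_{C'L^3}$, where $C'$ depends on $\mathcal C$, every chord of length at most $L^3$ is almost tangent to $\mathcal C$. Thus $Z=0$ there, and $\mathcal M(2S)\le L^CS^{-m}$ for large $L$. This is a contradiction. ∎
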